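\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\rat}{\dashrightarrow}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\title{Rational self-maps with balanced dynamical degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A dominant rational self-map of a complex projective variety of dimension $d$ is `balanced' if its topological degree exceeds $1$ and equals the $d$-th power of its first dynamical degree. We prove that a balanced self-map of a non-uniruled variety is birationally a finite quotient of an affine self-map of an abelian variety. On an arbitrary variety, the same conclusion holds if and only if the map preserves, up to a scalar, a rational pluricanonical form of finite volume. No assumption is made on the dimension or on the indeterminacies of the map.
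\end{abstract}

\maketitle

\section{Introduction}

The `dynamical degrees' $\lambda_0,\dots,\lambda_d$ of a dominant rational self-map $f$ of a $d$-dimensional projective variety $X$ measure how fast the degrees of subvarieties of codimension $0,\dots,d$ grow under pull-back by the iterates of $f$. The last one is the topological degree of $f$, and is at most $\lambda_1^d$. We call $f$ `balanced' if $\lambda_d=\lambda_1^d>1$. Multiplication by an integer $n\ge2$ on an abelian surface is balanced, and so is the rational map it induces on the Kummer surface. More generally, a `Kummer example' is a map birationally conjugate to one induced on a finite quotient $A/G$ of an abelian variety by an affine self-map of $A$. We prove that \emph{every balanced self-map of a non-uniruled variety is a Kummer example}, and we determine which balanced self-maps of uniruled varieties are Kummer examples (Theorem~\ref{main}). The problem is reduced to varieties with trivial canonical class in \S1, and solved in \S2.

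For morphisms, statements of this kind are known. A nonsingular variety of nonnegative Kodaira dimension with a polarized endomorphism is an \'etale quotient of an abelian variety \cite{Fa}. The analogue for normal non-uniruled varieties was conjectured by Nakayama and Zhang \cite{NZ2}, proved by Greb, Kebekus and Peternell \cite{GKP}, and extended to int-amplified endomorphisms by Meng \cite{Me}. Among the endomorphisms of projective space, the Kummer (or Latt\`es) examples are characterized by their measure of maximal entropy \cite{BD}. The problem of recognizing Kummer examples among \emph{rational} maps was taken up by Cantat \cite{Ca}, whose main results concern surfaces; we claim no novelty for $d\le2$. We are not aware of an earlier result of this type for maps with indeterminacies in higher dimension. Note that the problem cannot be solved by finding a model on which $f$ is a polarized endomorphism: such a model need not exist, even for a Kummer example (\S2.3).

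The argument centers on the divisors of $X$ which arise by blowing up the indeterminacies of the iterates of $f$ and mapping the exceptional divisors forward. If these add up to a big divisor, we show that pull-back by an iterate multiplies volumes by more than its topological degree, by a factor independent of the class (\S2.2); so $f$ is not balanced. Otherwise they define an invariant fibration, or they can be contracted. In both cases $f$ lifts to a cover of $X$ carrying a holomorphic $1$-form, and we conclude by induction on the dimension.

For K3 surfaces, the contribution of the exceptional curves to the degrees of a self-map is computed in \cite{De}. The way we use Siu's inequality in \S2.2 is borrowed from \cite{BFJ}, and the splitting along the Albanese map follows the pattern of \cite{NZ1}. The main external ingredients are minimal models in numerical dimension zero, Ambro's canonical bundle formula, and a theorem of H\"oring--Peternell and Gachet on cotangent sheaves. Each is stated where it is needed.

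\section{Covers and minimal models}

We work over $\C$. Varieties are irreducible and projective, and the irregularity $q$ and geometric genus $p_g$ are those of a nonsingular model.

Let $X$ be normal and $\Q$-factorial, of dimension $d\ge1$, with an ample divisor $H$. For real numerical divisor classes $\alpha,\beta\in N^1(X)$, we write $\alpha\le\beta$ if $\beta-\alpha$ is pseudoeffective. Volumes, and intersection numbers of nef classes, are monotone for this order. There is a constant $c$ such that
\begin{equation}\label{slice}
\alpha\le c\,(\alpha\cdot H^{d-1})\,H\qquad\text{for all }\alpha\ge0 .
\end{equation}
We will also use Siu's inequality \cite[Theorem 2.2.15]{La}:
\begin{equation}\label{siu}
\vol(\alpha-\beta)\ge\alpha^d-d\,\alpha^{d-1}\cdot\beta\qquad\text{for $\alpha,\beta$ nef.}
\end{equation}

A \emph{resolution} of a dominant map $f:X\rat X$ is a nonsingular variety $W$ with a birational morphism $\sigma:W\to X$ such that $\tau=f\circ\sigma$ is a morphism. The operator $f^*=\sigma_*\tau^*$ acts on divisors and on $N^1(X)$, preserving $\le$. Set
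$$\deg_i(f)=(\tau^*H)^i\cdot(\sigma^*H)^{d-i},\qquad \lambda_i(f)=\lim_{k\to\infty}\deg_i(f^k)^{1/k}.$$
The limits exist and are birational invariants \cite{DS}, and the ratios $\lambda_i/\lambda_{i-1}$ are nonincreasing in $i$. Hence $f$ is balanced if and only if $\lambda_i=\lambda^i$ for all $i$ and some $\lambda>1$. In that case
\begin{equation}\label{small}
\deg_{d-1}(f^k)/\lambda_d^k\longrightarrow0 .
\end{equation}

Let $g:Z\rat Z$ be dominant, with $e=\dim Z\ge1$. We say that $(Z,g)$ is a \emph{factor} of $(X,f)$ if $\pi\circ f=g\circ\pi$ for a dominant map $\pi:X\rat Z$. If $e=d$, we also say that $(X,f)$ is a \emph{cover} of $(Z,g)$. By the product formula of \cite{DN}, passing to a cover does not change the dynamical degrees, and for any factor there is a number $r>0$ with
$$\lambda_1(g)\le\lambda_1(f),\qquad r\,\lambda_{e-1}(g)\le\lambda_{d-1}(f),\qquad r\,\lambda_e(g)=\lambda_d(f).$$
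If $f$ is balanced, this gives $\lambda_e(g)/\lambda_{e-1}(g)\ge\lambda\ge\lambda_1(g)$. Therefore \emph{covers and factors of balanced maps are balanced}.

A \emph{Kummer example} is a map birationally conjugate to an endomorphism of $A/G$ which lifts to a surjective affine self-map of $A$. Here $A$ is an abelian variety, $G$ is a finite group of automorphisms of the variety $A$, and an affine map is a homomorphism followed by a translation. The degrees $\lambda_1$ and $\lambda_d$ are then the maximum and the product of the numbers $|z|^2$, as $z$ runs over the eigenvalues of the differential of the affine map. So a Kummer example is balanced precisely when these eigenvalues all have the same modulus, larger than $1$.

Next, let $\omega\ne0$ be a rational $m$-canonical form on $X$. By a divisorial valuation we mean $v=t\ord_E$, where $t\in\Q_{>0}$ and $E$ is a prime divisor over $X$, that is, on some nonsingular model. Set
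$$a_\omega(v)=t\left(1+\tfrac1m\ord_E\omega\right).$$
If $\pi:X'\rat X$ is dominant and generically finite, the Hurwitz formula gives
\begin{equation}\label{hur}
a_{\pi^*\omega}(v')=a_\omega(v'\circ\pi^*)
\end{equation}
for each divisorial valuation $v'$ of $\C(X')$. We call $\omega$ \emph{integrable} if $a_\omega(v)>0$ for all $v$; this is equivalent to $\int_X|\omega|^{2/m}<\infty$. It is an \emph{eigenform} of $f$ if $f^*\omega$ is a constant multiple of $\omega$.

\begin{lemma}\label{root}
If $f$ has an integrable eigenform, then $(X,f)$ has a cover with $p_g>0$.
\end{lemma}

\begin{proof}
Write the eigenform as $\omega=\varphi\,\eta^m$, with $\eta$ a rational $d$-form, and let $X'$ be a nonsingular variety with function field $\C(X)(\varphi^{1/m})$. As $f^*\varphi$ is a constant multiple of $\varphi\cdot(\eta/f^*\eta)^m$, all its $m$-th roots lie in $\C(X')$. So $f$ lifts to $X'$. By \eqref{hur}, the $d$-form $\varphi^{1/m}\eta$ has order $>-1$ along every prime divisor of $X'$, hence is regular.
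\end{proof}

Let $D$ be a pseudoeffective divisor on $X$, and let $\mu:X'\to X$ be a desingularization. Nakayama's decomposition \cite[Chapter III]{Na} writes $\mu^*D$ as the sum of an effective real divisor and a positive part $P$. The class of $P$ lies in the movable cone, the closed cone spanned by the linear systems without fixed components. One says that $D$ has \emph{numerical dimension zero} if $P\equiv0$.

\begin{lemma}\label{nu}
Let $f$ be balanced, and let $D$ be pseudoeffective, with $(f^k)^*D\le D$ for all $k\ge1$. Then $D$ has numerical dimension zero.
\end{lemma}

\begin{proof}
Fix $H'$ ample on $X'$. Choose a resolution $W$ of $f^k$ for which $\tau$ lifts to a morphism $\tau':W\to X'$, and put $\gamma=(\tau'^*H')^{d-1}$.

Let $T$ be an effective real divisor on $X'$, no component of which is the image of a $\sigma$-exceptional divisor. The $\sigma$-exceptional components of $\tau'^*T$ are then contracted by $\tau'$, so they have degree $0$ on $\gamma$. The rest of $\tau'^*T$ is at most $\sigma^*\sigma_*\tau'^*T$. Hence
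$$\lambda_d^k\;T\cdot H'^{\,d-1}=\tau'^*T\cdot\gamma\le\sigma^*\sigma_*\tau'^*T\cdot\gamma .$$
Every movable class is a limit of classes of such divisors, so this inequality holds for $P$ in place of $T$. Since $\sigma_*\tau'^*P\le(f^k)^*D\le D$, we get
$$\lambda_d^k\;P\cdot H'^{\,d-1}\le\sigma^*D\cdot\gamma\le c\,\deg_{d-1}(f^k),$$
with $c$ independent of $k$: indeed, $D$ and $H'$ are bounded by multiples of $H$ and $\mu^*H$. By \eqref{small} and \eqref{slice}, $P\equiv0$.
\end{proof}

We combine this with a result of Druel, Gongyo and Nakayama \cite{Dr,Go,Na}:

\smallskip\noindent
(M) \emph{Let $(X,\Delta)$ be a $\Q$-factorial klt pair, with $\Delta$ a $\Q$-divisor, such that $K_X+\Delta$ is pseudoeffective of numerical dimension zero. Then some $(K_X+\Delta)$-minimal model program ends with a $\Q$-factorial klt pair $(Y,\Delta_Y)$ such that $K_Y+\Delta_Y\sim_\Q0$.}
\smallskip

We will call a variety \emph{minimal} if it is $\Q$-factorial and terminal, and its canonical divisor is linearly equivalent to $0$.

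\begin{proposition}\label{min}
Let $f$ be a balanced self-map of a non-uniruled variety $X$. Then $f$ has an integrable eigenform. If moreover $p_g(X)>0$, then $X$ is birational to a minimal variety.
\end{proposition}

\begin{proof}
We may assume that $X$ is nonsingular; then $K_X$ is pseudoeffective \cite{BDPP}. On a resolution of $f^k$ we have $\tau^*K_X\le K_W$, so that $(f^k)^*K_X\le K_X$. By Lemma~\ref{nu} and (M), $X$ has a $\Q$-factorial terminal model $Y$ with $mK_Y\sim0$ for some $m\ge1$. Thus $H^0(X,mK_X)$ has dimension $1$, and a generator is an integrable eigenform. If $p_g>0$, then $K_Y$ is effective and torsion, hence trivial.
\end{proof}

The Albanese map of a minimal variety is described by Kawamata \cite[Theorem 8.3]{Ka}:

\smallskip\noindent
(K) \emph{If $X$ is minimal, the Albanese map $X\to B$ is surjective with connected fibers, and becomes a trivial bundle after base change by an isogeny.}
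\smallskip

In particular $q(X)\le d$, and equality holds only if $X$ is an abelian variety.

\begin{lemma}\label{crit}
A balanced map which has a cover on an abelian variety is a Kummer example.
\end{lemma}

\begin{proof}
Let $K=\C(X)\subset\C(A)$ be the given extension. Extend the endomorphism of $\C(A)$ lifting $f^*$ to an endomorphism $\phi$ of an algebraic closure. The composite fields $K\cdot\phi^k(\C(A))$ form a decreasing sequence of finite extensions of $K$. So they are eventually equal to a field $K'$, and $K'=K\cdot\phi(K')$.

Write $K'=K(x)$, and let $P$ be the minimal polynomial of $x$ over $K$. Then $K'=K(\phi(x))$, so by degrees $\phi(P)$ is the minimal polynomial of $\phi(x)$. Both $P$ and $\phi(P)$ therefore have as splitting field the Galois closure $K''$ of $K'/K$. It follows that $\phi(K'')\subset K''$, so that $K''$ is the function field of a cover of $(X,f)$.

This cover is balanced. It has $p_g>0$ and $q\ge d$, since $K''$ is a finite extension of $\phi^k(\C(A))\cong\C(A)$. By Proposition~\ref{min} and (K), $K''=\C(A'')$ for an abelian variety $A''$. Rational self-maps of $A''$ are affine. Hence $G=\operatorname{Gal}(K''/K)$ acts on $A''$, and $\phi$ comes from an affine map. Its composition with $A''\to A''/G$ is $G$-invariant, so it descends to an endomorphism of $A''/G$, which is conjugate to $f$.
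\end{proof}

\section{Classification of balanced maps}

\subsection{Branch divisors}
In this subsection and the next, $X$ is minimal and $f$ is any dominant rational self-map of $X$. Let $\omega$ be a generator of $H^0(X,K_X)$; it is an eigenform of $f$.

For a prime divisor $E$ over $X$ we have $\ord_E\circ f^*=m_E\ord_{f(E)}$, for a prime divisor $f(E)$ over $X$ and an integer $m_E\ge1$. The map $E\mapsto f(E)$ is surjective, with finite fibers. Let $\cD$ be the set of prime divisors of $X$ itself; the other prime divisors over $X$ are \emph{exceptional}.

\begin{lemma}\label{etale}
If $T\in\cD$, then $f(T)\in\cD$ and $m_T=1$. In particular $(f^k)^*=(f^*)^k$ on divisors.
\end{lemma}

\begin{proof}
As $X$ is terminal, $a_\omega(\ord_E)$ is a positive integer, equal to $1$ exactly when $E\in\cD$. By \eqref{hur}, $1=a_\omega(\ord_T)=m_T\,a_\omega(\ord_{f(T)})$, and this gives the first assertion. So the coefficient of $T$ in $f^*D$ is the coefficient of $f(T)$ in $D$, and the second follows.
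\end{proof}

We call $C\in\cD$ a \emph{branch divisor} if $C=f^k(E)$ for some $k\ge1$ and some exceptional $E$. By the lemma, preimages of exceptional divisors are exceptional, so any larger $k$ will do as well. The set $\cB$ of branch divisors may be infinite, and $f(\cB)\subset\cB$. Thus the sets
$$\cB_j=\{T\in\cD: f^j(T)\in\cB\},\qquad j\ge0,$$
increase with $j$. Let $R_j$ be the ring of rational functions on $X$ all of whose polar components lie in $\cB_j$. Write $R=R_0$, and let $L$ be the field of fractions of $R$.

\begin{lemma}\label{field}
\emph{(i)} Every element of $R_j$ is integral over $(f^j)^*R$.

\emph{(ii)} The field $L$ is algebraically closed in $\C(X)$, and $f^*L\subset L$.
\end{lemma}

\begin{proof}
(i) Let $\varphi\in R_j$, and write the coefficients of its minimal polynomial over $(f^j)^*\C(X)$ as $(f^j)^*\psi_i$. If $C\in\cD\setminus\cB$, then every $E$ with $f^j(E)=C$ lies in $\cD\setminus\cB_j$, so that $\ord_E\varphi\ge0$. Hence $\varphi$ is integral over $(f^j)^*\mathcal O_{X,C}$, and the $\psi_i$ are regular along $C$. That is, $\psi_i\in R$.

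(ii) The ring $R$ is an intersection of valuation rings of $\C(X)$, so it is integrally closed in $\C(X)$. An element algebraic over $L$ becomes integral over $R$ after multiplication by a nonzero element of $R$, hence lies in $L$. By (i) with $j=1$, the elements of $L$ are algebraic over $f^*L$. The two fields have the same transcendence degree, so the elements of $f^*L$ are algebraic over $L$, and belong to $L$.
\end{proof}

\subsection{Excess volume}
The next statement excludes the possibility that $L=\C(X)$ when $f$ is balanced.

\begin{proposition}\label{excess}
If a sum $D$ of distinct branch divisors is big, then $\lambda_1(f)^d>\lambda_d(f)$.
\end{proposition}

The proof occupies this subsection. Replacing $f$ by an iterate, we may assume that each component of $D$ is of the form $f(E_i)$, with $E_i$ exceptional. Put $\delta=\lambda_d(f)$. We will find $c>0$ such that
\begin{equation}\label{gain}
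\vol(f^*\alpha)\ge(1+c)\,\delta\,\vol(\alpha)\qquad\text{for all big rational classes }\alpha .
\end{equation}
This suffices. Indeed, by Lemma~\ref{etale} it gives $\vol((f^k)^*H)\ge(1+c)^k\delta^kH^d$, while by \eqref{slice} this volume is at most a constant times $\deg_1(f^k)^d$. The point is that $c$ must not depend on $\alpha$, since the rays of the classes $(f^k)^*H$ may approach the boundary of the big cone.

Let $\overline W\to X$ be the normalization of $X$ in the field extension given by $f^*$. It is finite, and the $E_i$ are prime divisors on $\overline W$. Let $I$ be the ideal sheaf of their union. Choose a resolution $W$ of $f$ on which $I$ pulls back to the ideal of an effective divisor $E$.

Let $X'\to X$ be any birational morphism from a nonsingular variety. Choose a birational morphism $W'\to W$, with $W'$ nonsingular, such that $\tau$ lifts to a morphism $\tau':W'\to X'$. We omit the notation for pull-backs by $X'\to X$ and $W'\to W$.

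\begin{claim}\label{norm}
\emph{(i)} The divisor $E$ is $\sigma$-exceptional.

\emph{(ii)} The divisor $\tau'_*E-D$ on $X'$ is effective.
\end{claim}

\begin{proof}
A component of $E$ other than the $E_i$ has image of codimension $\ge2$ in $\overline W$. So it is contracted by $\tau$, and by Lemma~\ref{etale} it is not in $\cD$. This proves (i).

For (ii), let $C$ be a prime divisor of $X'$. Its coefficient in $\tau'_*E$ is
$$\sum_T\,[\C(T):\C(C)]\,\ord_T(I),$$
the sum being over the prime divisors $T$ of $W'$ which map onto $C$. Choose an affine open set $V\subset X$ meeting the image of $C$, and a general section $h$ of $I$ over the preimage of $V$ in $\overline W$. Then $\ord_T(h)=\ord_T(I)$ for all these $T$, so the sum equals the order along $C$ of the norm of $h$. This norm is regular on $V$ and vanishes on $D\cap V$. Since $D$ is reduced and $\Q$-Cartier, its order along $C$ is at least that of $D$.
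\end{proof}

Write $E=H_1-H_2$, with $H_1,H_2$ ample on $W$. As $D$ and $\tau^*H$ are big, there are constants $c_1,c_2>0$ such that $c_1H\le D$ and $H_i\le c_2\,\tau^*H$.

Now let $\alpha$ be a big rational class. By Fujita approximation \cite[Theorem 11.4.4]{La}, there is a nef and big class $N\le\alpha$ on some $X'$, with $N^d$ as close to $\vol(\alpha)$ as we wish. Set
$$\beta=\tau'^*N,\qquad \epsilon=\frac{N^d}{d\,N^{d-1}\cdot H};$$
thus $\beta^d=\delta N^d$. By \eqref{siu} we have $\epsilon H\le N$, hence
\begin{equation}\label{second}
\epsilon H_i\le c_2\,\beta\qquad(i=1,2).
\end{equation}
By Claim~\ref{norm}(ii) and the projection formula,
\begin{equation}\label{first}
d\,\epsilon\,\beta^{d-1}\cdot E\ge d\,\epsilon\,N^{d-1}\cdot D\ge c_1N^d=\frac{c_1}\delta\,\beta^d .
\end{equation}
For $t=s\epsilon$, with $0<s\le1$, apply \eqref{siu} to the nef classes $\beta+tH_1$ and $tH_2$:
\begin{align*}
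\vol(\beta+tE)&\ge\beta^d+d\,t\,\beta^{d-1}\cdot E-d\sum_{j=1}^{d-1}\binom{d-1}j t^{j+1}\beta^{d-1-j}\cdot H_1^j\cdot H_2\\
&\ge\left(1+\frac{c_1}\delta\,s-c_3\,s^2\right)\beta^d .
\end{align*}
The second line follows from \eqref{second} and \eqref{first}, with $c_3$ depending only on $c_2$ and $d$. Fix $s$ so small that $c=c_1s/\delta-c_3s^2$ is positive. This choice is independent of $\alpha$ and $N$.

By Claim~\ref{norm}(i), the push-forward of $\beta+tE$ by the birational morphism $W'\to W\overset\sigma\to X$ is at most $f^*\alpha$. Volume does not decrease under birational push-forward, so
$$\vol(f^*\alpha)\ge(1+c)\,\delta\,N^d .$$
Letting $N^d$ tend to $\vol(\alpha)$ gives \eqref{gain}, and Proposition~\ref{excess} follows.\qed

\subsection{The classification}
We can now state the main result.

\begin{theorem}\label{main}
Let $f$ be a dominant rational self-map of a complex projective variety $X$ of dimension $d$, with $\lambda_d(f)=\lambda_1(f)^d>1$.

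\emph{(i)} If $X$ is not uniruled, then $f$ is a Kummer example.

\emph{(ii)} In general, $f$ is a Kummer example if and only if it has an integrable eigenform.
\end{theorem}

For $X=\mathbb P^1$, the maps in (ii) are the classical Latt\`es maps. For an example on a K3 surface, let $C$ be an elliptic curve. The endomorphism $(x,y)\mapsto(2x+y,2y)$ of $C\times C$ induces a map $f$ on the Kummer surface, with $\lambda_1=4$ and $\lambda_2=16$. Here $\deg_1(f^k)$ grows like $k^24^k$, so no iterate of $f$ is conjugate to a polarized endomorphism.

The hypothesis cannot be weakened to $\lambda_d>\lambda_{d-1}$. Let $S$ be the minimal resolution of the Kummer quartic of a Jacobian surface with Picard number $1$. Let $h$ be the hyperplane class, $E$ the curve over a node, and $\iota$ the involution defined by projection from that node. Then $\iota^*h=3h-4E$ and $\iota^*E=2h-3E$. The map $m$ induced by multiplication by $3$ satisfies $m^*h=9h$ and $m^*E=E$. Both operators fix the classes of the curves over the other nodes. By Lemma~\ref{etale}, $f=\iota\circ m$ has
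$$\lambda_1=12+3\sqrt{17},\qquad\lambda_2=81,$$
so that $\lambda_1<\lambda_2<\lambda_1^2$. An abelian surface dominating $S$ has a transcendental lattice of rank $5$, hence Picard number $1$ and endomorphism ring $\Z$. So its affine maps satisfy $\lambda_2=\lambda_1^2$, and $f$ is not a Kummer example.

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{min}, (i) follows from (ii). For a Kummer example, the $|G|$-th power of an invariant volume form on $A$ descends to an eigenform, which is integrable by \eqref{hur}. We prove the converse by induction on $d$. The main step is the following.

\begin{lemma}\label{irreg}
Assume that Theorem~\ref{main} holds in dimension less than $d$. Let $f$ be a balanced self-map of a minimal variety $X$ of dimension $d$, with $q(X)=0$. Then $(X,f)$ has a cover with $q>0$.
\end{lemma}

Grant this for now, and let $f$ be balanced, with an integrable eigenform. By Lemma~\ref{crit} it is enough to find a cover on an abelian variety, so we may replace $(X,f)$ by any cover. By Lemma~\ref{root} we may assume $p_g(X)>0$. Then every cover is birational to a minimal variety (Proposition~\ref{min}), and has $q\le d$. We may thus assume that $X$ is minimal, and that no cover has larger irregularity. By Lemma~\ref{irreg}, $q(X)>0$.

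The map $f$ induces an affine self-map of the Albanese variety $B$. By (K), the base change of $X\to B$ under multiplication by a suitable integer is a product $F\times B$. Affine maps of $B$ lift through this multiplication, so $f$ lifts to a map
$$(x,b)\mapsto(h(x,b),\,g(b))$$
of $F\times B$. If $F$ is a point we are done, so let $n=\dim F>0$. The variety $F$ has canonical singularities and trivial canonical class, and $q(F)=0$ by our choice of $X$.

We show that $h$ does not depend on $b$. Let $F'$ be a desingularization of $F$, with volume form $\omega_F$. Since $F$ has rational singularities, Hodge symmetry and Serre duality give
$$h^0(F',\Omega^{n-1})=h^{n-1}(F,\mathcal O_F)=h^1(F,\mathcal O_F)=0 .$$
So the regular form $h^*\omega_F$ on $F'\times B$ has no component in $H^0(F',\Omega^{n-1})\otimes H^0(B,\Omega^1)$. At a general point this says that
$$\omega_F\bigl(dh(\xi),dh(\xi_1),\dots,dh(\xi_{n-1})\bigr)=0$$
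for all $\xi$ tangent to $B$ and $\xi_i$ tangent to $F$. As $dh$ is an isomorphism on the tangent space of $F$, we get $dh(\xi)=0$.

Thus $(F,h)$ is a factor, and is balanced. By induction it has a cover on an abelian variety $A$, and $A\times B$ gives the required cover of $(X,f)$. The theorem is now reduced to Lemma~\ref{irreg}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{irreg}]
We use the notation of \S2.1. Let $e$ be the transcendence degree of $L$. If $e=d$, then $R$ contains $d$ algebraically independent functions. The sum of their polar components is then a big sum of branch divisors, contrary to Proposition~\ref{excess}. The two remaining cases are treated in Claims~\ref{zero} and~\ref{inter}.
\end{proof}

For the first we need the following theorem. It is due to H\"oring and Peternell \cite{HP} for canonical varieties smooth in codimension $2$, and to Gachet \cite{Ga} in general. Here $\Sym^{[i]}$ denotes the reflexive symmetric power.

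\smallskip\noindent
(P) \emph{Let $Y$ be a klt variety with $K_Y\equiv0$, and let $H_Y$ be an ample Cartier divisor. Assume that $H^0(Y,\Sym^{[i]}\Omega^1_Y\otimes\mathcal O(jH_Y))\ne0$ for pairs of positive integers $(i,j)$ with $i/j$ arbitrarily large. Then $Y$ has a finite cover, \'etale in codimension $1$, with $q>0$.}

\begin{claim}\label{zero}
Lemma~\ref{irreg} holds if $e=0$.
\end{claim}

\begin{proof}
Here $R=\C$, so $R_j=\C$ for all $j$ by Lemma~\ref{field}(i). Since $q(X)=0$, a numerical relation among divisors in $\cB_j$ would give a nonconstant function in $R_j$. So the cardinality of $\cB_j$ is at most the Picard number of $X$, and $\cB_\infty=\bigcup_j\cB_j$ is finite.

For $T\in\cD$, we have $T\in\cB_\infty$ if and only if $f(T)\in\cB_\infty$. The sum $D$ of the divisors in $\cB_\infty$ therefore satisfies $(f^k)^*D=D$ for all $k$, by Lemma~\ref{etale}. By Lemma~\ref{nu} it has numerical dimension zero. Apply (M) to $(X,\epsilon D)$, for a small rational $\epsilon>0$, and let $Y$ be the resulting variety. Only components of $D$ can be contracted. All of them are, since $K_Y\sim0$ and $K_Y+\epsilon D_Y\sim_\Q0$. Thus $Y$ is isomorphic in codimension $1$ to
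$$U=X_{\mathrm{reg}}\setminus\operatorname{Supp}D .$$

We check that $Y$ satisfies the hypothesis of (P). We may assume that $H$ is effective, and bounds the poles of a nonzero rational $1$-form $\eta$. Put $\delta=\lambda_d(f)$. Let $\eta_k$ be the product, in the symmetric algebra, of the pull-backs of $\eta$ by the $\delta^k$ local inverses of $f^k$. This is a nonzero rational section of $\Sym^{\delta^k}\Omega^1_X$.

If $C\in\cD\setminus\cB$, then all the divisors mapping to $C$ under $f^k$ are in $\cD$, and $f^k$ is \'etale at their generic points. Hence the poles of $\eta_k$ on $U$ are bounded by $P_k=\tau_*\sigma^*H$, computed on a resolution of $f^k$. We have $P_k\cdot H^{d-1}=\deg_{d-1}(f^k)$. So by \eqref{slice} there are positive integers $j_k=O(\deg_{d-1}(f^k))$ such that $j_kH_Y$ minus the transform of $P_k$ is big on $Y$. A suitable power $\eta_k^m$ then gives a nonzero section of
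$$\Sym^{[m\delta^k]}\Omega^1_Y\otimes\mathcal O(mj_kH_Y),$$
and $\delta^k/j_k\to\infty$ by \eqref{small}.

By (P) and purity of the branch locus, $U$ has a connected finite \'etale cover, say of degree $n$, whose projective models have $q>0$. It remains to lift $f$. Let $\Gamma$ be the intersection of all subgroups of index $\le n$ in the finitely generated group $\pi_1(U)$. It has finite index, and every endomorphism of $\pi_1(U)$ maps it into itself. By Lemma~\ref{etale} and the invariance of $\cB_\infty$, $f$ restricts to a morphism $U_0\to U$, where $U\setminus U_0$ has codimension $\ge2$. Since $\pi_1(U_0)=\pi_1(U)$, the map $f$ lifts to the cover defined by $\Gamma$. This cover dominates the previous one, so it has $q>0$.
\end{proof}

For the second case we need Ambro's theorem \cite[Theorem 0.2]{Am}, which we state for the boundary $-\operatorname{div}\omega$.

\smallskip\noindent
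(A) \emph{Let $\omega\ne0$ be a regular $d$-form on a nonsingular model of $X$, and let $L\supsetneq\C$ be a subfield which is algebraically closed in $\C(X)$. Assume that $L$ contains every function $\varphi$ such that $\varphi\,\omega$ has no pole along the divisorial valuations trivial on $L$. For a divisorial valuation $u$ of $L$, set}
$$b(u)=\inf\{a_\omega(v): v\text{ divisorial},\ v|_L=u\}.$$
\emph{Then $b(u)>0$. Moreover, if $\eta$ is a nonzero rational form of top degree for $L$, there are a nonsingular model $Z$ of $L$ and a nef $\Q$-divisor $M$ on $Z$ such that $u(M)=b(u)-a_\eta(u)$ for all $u$.}
\smallskip

(The numbers $b(u)$ are the log canonical thresholds defining the discriminant of the fibration, and $M$ is its moduli part.)

\begin{claim}\label{inter}
Lemma~\ref{irreg} holds if $0<e<d$.
\end{claim}

\begin{proof}
We first check the hypothesis of (A). Let $\varphi$ be a function as in the statement, and let $T\in\cD\setminus\cB$ be one of its polar components. Then $\ord_T$ is nonnegative on $R$ and nontrivial on $L$, so some nonzero element of $R$ vanishes on $T$. Multiplying $\varphi$ by a product of such elements gives an element of $R$. Hence $\varphi\in L$.

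Let then $Z$ and $M$ be as in (A). By Lemma~\ref{field}(ii), $f$ induces a map $g:Z\rat Z$, which is balanced. We have
\begin{equation}\label{inv}
b(u\circ g^*)=b(u)\qquad\text{for all }u.
\end{equation}
Indeed, $v\mapsto v\circ f^*$ preserves $a_\omega$ by \eqref{hur}, and sends valuations extending $u$ to valuations extending $u\circ g^*$. It is onto for the following reason. The field $f^*L$ is algebraically closed in $f^*\C(X)$, and $L$ is finite over $f^*L$. So $f^*\C(X)$ and $L$ are linearly disjoint over $f^*L$. Valuations of these two fields which agree on $f^*L$ then have a common extension to their composite, and hence to $\C(X)$.

On a resolution of $g^k$, it follows from \eqref{inv} and \eqref{hur} that $\tau^*M-\sigma^*M$ is the divisor of the function $\eta/(g^k)^*\eta$. For $H_Z$ ample on $Z$, we get
$$\lambda_e(g)^k\;M\cdot H_Z^{e-1}=\sigma^*M\cdot(\tau^*H_Z)^{e-1}\le c\,\deg_{e-1}(g^k),$$
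with $c$ independent of $k$. As $M$ is nef, \eqref{small} implies $M\equiv0$. Since $q(Z)\le q(X)=0$, some positive multiple $mM$ is the divisor of a function $\psi$.

The form $\zeta=\psi\,\eta^m$ satisfies $a_\zeta=b$, so it is integrable. By \eqref{inv}, $g^*\zeta/\zeta$ has no zeros or poles, so $\zeta$ is an eigenform of $g$. By Theorem~\ref{main} in dimension $e$, the pair $(Z,g)$ has a cover $(A,g')$ on an abelian variety. The ring $\C(X)\otimes_L\C(A)$ is a field, and with the endomorphism $f^*\otimes g'^*$ it defines a cover of $(X,f)$. This cover dominates $A$, so it has $q\ge e>0$.
\end{proof}

The proofs of Lemma~\ref{irreg} and Theorem~\ref{main} are now complete.

On a variety with trivial canonical class, the hypothesis of the theorem can be checked without iterating the map.

\begin{corollary}
Let $X$ be a nonsingular variety of dimension $d$ with $K_X\sim0$, and let $f:X\rat X$ have topological degree $\delta>1$. Then the spectral radius of $f^*$ on $N^1(X)$ is at least $\delta^{1/d}$. If equality holds, then $f$ is a Kummer example; in particular, $X$ is birational to a finite quotient of an abelian variety.
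\end{corollary}

\begin{proof}
By Lemma~\ref{etale} the spectral radius equals $\lambda_1(f)$, so Theorem~\ref{main}(i) applies.
\end{proof}

The theorem also constrains balanced maps which have no eigenform.

\begin{corollary}
Let $f$ be a balanced self-map of a nonsingular variety $X$ which is not rationally connected. Then $f$ induces a Kummer example on the base of the maximal rationally connected fibration of $X$.
\end{corollary}

\begin{proof}
The base has positive dimension, and is not uniruled \cite{GHS}. Since $f$ sends rational curves through general points to rational curves, the base is a factor of $(X,f)$. The induced map is therefore balanced.
\end{proof}

\subsection{Concluding remarks}
The equality $\lambda_d=\lambda_1^d$ enters the proof only through Proposition~\ref{excess}. The other steps use just the inequality $\lambda_d>\lambda_{d-1}$, which also passes to covers and factors. For the map $\iota\circ m$ of \S2.3 it is this one step that fails.

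Integrability cannot be dropped from Theorem~\ref{main}(ii). The self-map $z\mapsto z^2$ of $\mathbb P^1$ is balanced and has the eigenform $dz/z$, but is covered by no map of an elliptic curve. We do not know whether every balanced map with an eigenform satisfying $a_\omega\ge0$ is covered by an affine map of a semiabelian variety. Lemma~\ref{etale} is not available in that setting.

Finally, the theorem is false in positive characteristic, since the Frobenius endomorphism of any variety of positive dimension over a finite field is balanced. Our argument says nothing about separable maps in that case.

\begin{thebibliography}{99}

\bibitem{Am} F.~Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. \textbf{67} (2004), 229--255.

\bibitem{BD} F.~Berteloot, C.~Dupont, \emph{Une caract\'erisation des endomorphismes de Latt\`es par leur mesure de Green}, Comment. Math. Helv. \textbf{80} (2005), 433--454.

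\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun, T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

\bibitem{BFJ} S.~Boucksom, C.~Favre, M.~Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. \textbf{18} (2009), 279--308.

\bibitem{Ca} S.~Cantat, \emph{Caract\'erisation des exemples de Latt\`es et de Kummer}, Compos. Math. \textbf{144} (2008), 1235--1270.

\bibitem{De} T.~Dedieu, \emph{Severi varieties and self rational maps of K3 surfaces}, Internat. J. Math. \textbf{20} (2009), 1455--1477.

\bibitem{DN} T.-C.~Dinh, V.-A.~Nguy\^en, \emph{Comparison of dynamical degrees for semi-conjugate meromorphic maps}, Comment. Math. Helv. \textbf{86} (2011), 817--840.

\bibitem{DS} T.-C.~Dinh, N.~Sibony, \emph{Une borne sup\'erieure pour l'entropie topologique d'une application rationnelle}, Ann. of Math. \textbf{161} (2005), 1637--1644.

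\bibitem{Dr} S.~Druel, \emph{Quelques remarques sur la d\'ecomposition de Zariski divisorielle sur les vari\'et\'es dont la premi\`ere classe de Chern est nulle}, Math. Z. \textbf{267} (2011), 413--423.

\bibitem{Fa} N.~Fakhruddin, \emph{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. \textbf{18} (2003), 109--122.

\bibitem{Ga} C.~Gachet, \emph{Positivity of the cotangent sheaf of singular Calabi--Yau varieties}, Math. Res. Lett. \textbf{29} (2022), 339--372.

\bibitem{Go} Y.~Gongyo, \emph{On the minimal model theory for dlt pairs of numerical log Kodaira dimension zero}, Math. Res. Lett. \textbf{18} (2011), 991--1000.

\bibitem{GHS} T.~Graber, J.~Harris, J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem{GKP} D.~Greb, S.~Kebekus, T.~Peternell, \emph{\'Etale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties}, Duke Math. J. \textbf{165} (2016), 1965--2004.

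\bibitem{HP} A.~H\"oring, T.~Peternell, \emph{Algebraic integrability of foliations with numerically trivial canonical bundle}, Invent. Math. \textbf{216} (2019), 395--419.

\bibitem{Ka} Y.~Kawamata, \emph{Minimal models and the Kodaira dimension of algebraic fiber spaces}, J. Reine Angew. Math. \textbf{363} (1985), 1--46.

\bibitem{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem{Me} S.~Meng, \emph{Building blocks of amplified endomorphisms of normal projective varieties}, Math. Z. \textbf{294} (2020), 1727--1747.

\bibitem{Na} N.~Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs \textbf{14}, Math. Soc. Japan, 2004.

\bibitem{NZ1} N.~Nakayama, D.-Q.~Zhang, \emph{Building blocks of \'etale endomorphisms of complex projective manifolds}, Proc. London Math. Soc. \textbf{99} (2009), 725--756.

\bibitem{NZ2} N.~Nakayama, D.-Q.~Zhang, \emph{Polarized endomorphisms of complex normal varieties}, Math. Ann. \textbf{346} (2010), 991--1018.

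\end{thebibliography}

\end{document}
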